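# Diffuse and sharp Alexandrov theorems in rotationally symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the symmetry theorems of Gidas–Ni–Nirenberg and of Alexandrov to rotationally symmetric manifolds with strictly convex distance spheres and decreasing radial curvature. Positive solutions of isotropic uniformly elliptic equations are radial. In particular, volume-constrained critical points of the Allen–Cahn energy that vanish at infinity are centered diffuse balls, whatever the interface width. Closed embedded elliptic Weingarten hypersurfaces are centered spheres. These spaces have no reflections off the pole. We replace moving planes by a family of sets of pairs of points, defined as causal futures in an auxiliary Lorentzian manifold.

## 1. Introduction

### 1.1. Overview

Maggi and Restrepo [MR] study in $\mathbb R^n$ the minimization of
$$\mathcal{AC}_\sigma(u)=\sigma\int|\nabla u|^2+\frac1\sigma\int W(u)$$
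with $\int V(u)$ prescribed. Here $W\in C^{2,1}[0,1]$ is a non-degenerate double-well potential with wells $0$ and $1$, and $V(t)=(\int_0^t\sqrt W)^{n/(n-1)}$. The critical points solve
$$-2\sigma^2\Delta u=\sigma\ell\,V'(u)-W'(u)\tag{1.1}$$
and are the diffuse counterpart of boundaries with constant mean curvature. It is shown in [MR] that, for $\sigma\ell$ positive and small, every non-zero solution vanishing at infinity is a translate of a radial minimizer.

The geometric part of this diffuse Alexandrov theorem is radial symmetry, which comes from [GNN2]. It rests on Alexandrov's reflection method [Al], and so needs a mirror through every point and in every direction. Only space forms have so many mirrors.

For sharp interfaces, Brendle [Br] went beyond space forms. He proved Alexandrov's theorem in a large class of warped products, using an integral inequality for the mean curvature. Two basic questions remain.

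(a) Is there a diffuse theorem in such spaces? More generally, does the Gidas–Ni–Nirenberg theorem survive without reflections?

(b) Does Alexandrov's theorem hold there for all elliptic curvature functions, as it does in $\mathbb R^n$?

We answer both when the radial curvature decreases, by extending the reflection method itself.

### 1.2. Statement of the main theorem

**Assumptions on the space.** Let $n\ge2$ and $0<\bar r\le\infty$. Let $M=\{x\in\mathbb R^n:|x|<\bar r\}$ carry a smooth metric
$$g=dr^2+h(r)^2g_{\mathbb S^{n-1}},\qquad r=|x|.$$
We write $o$ for the pole and $B_R=\{r<R\}$. Planes containing $\partial_r$ have sectional curvature $K=-h''/h$. We assume
$$h'>0\quad\text{and}\quad K\ \text{is nonincreasing on }[0,\bar r).\tag{1.2}$$
No sign is imposed on $K$, and conjugate points are allowed. Examples are paraboloids, the cigar $h=\tanh r$, and the Cartan–Hadamard model $h=re^{r^2}$.

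**Assumptions on the equation.** The function $F(u,\xi,A)$, with $\xi\in\mathbb R^n$ and $A$ symmetric, is invariant under the action of $O(n)$ on $(\xi,A)$. On the range of the solution we require
$$F(u,\xi,A)-F(u',\xi',A')\ge\mathcal M^-(A-A')-L|\xi-\xi'|-L|u-u'|,\tag{1.3}$$
where $\mathcal M^-$ is Pucci's minimal operator with fixed ellipticity constants. This includes $\Delta u+f(u)$ for every locally Lipschitz $f$, of either sign. For entire solutions we also assume that, for some $c_0,u_*>0$,
$$F(u,\xi,A)-F(u',\xi,A)\ge c_0(u'-u)\qquad\text{if }0\le u\le u'\le u_*.\tag{1.4}$$

**Assumptions on the curvature function.** The function $G$ is symmetric and $C^1$ on an open, convex, symmetric set $\Gamma\subset\mathbb R^{n-1}$, and all its partial derivatives are positive. Principal curvatures $\kappa_1\le\dots\le\kappa_{n-1}$ are oriented to be positive on $\partial B_R$.

**Theorem 1.1 (Main theorem).** *Assume (1.2) and (1.3).*

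**(i) Balls.** *Let $R<\bar r$, and let $u\in C^2(B_R)\cap C^0(\overline{B_R})$ satisfy $F(u,\nabla u,\nabla^2u)=0$ and $u>0$ in $B_R$, with $u=0$ on $\partial B_R$. Then $u$ is a strictly decreasing function of $r$.*

**(ii) Entire solutions.** *Let $\bar r=\infty$, let $K$ be strictly decreasing, and assume (1.4). Every positive $C^2$ solution of $F(u,\nabla u,\nabla^2u)=0$ on $M$ that vanishes at infinity is a strictly decreasing function of $r$.*

**(iii) Hypersurfaces.** *Let $K$ be strictly decreasing, and let $\Omega\Subset M$ be a non-empty open set with smooth boundary. If $\kappa\in\Gamma$ and $G(\kappa)$ is constant on $\partial\Omega$, then $\Omega=B_R$ for some $R$.*

**(iv) Flows.** *Let $\bar r=\infty$. Let $u\ge0$ be continuous on $M\times[0,T]$ and vanish at infinity uniformly in $t$. Suppose that for $t>0$ it is a classical solution of $\partial_tu=F_t(u,\nabla u,\nabla^2u)$, with (1.3) uniform in $t$. If $u(\cdot,0)=0$ outside $B_\lambda$, then $u(x,t)\ge u(y,t)$ for all $t$ in each of these cases:*

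- *$r(y)\ge r(x)+2\lambda$;*
- *$x$ lies on the segment from $o$ to $y$, and $r(x)+r(y)\ge2\lambda$.*

**Corollary 1.2 (Diffuse Alexandrov theorem).** *Assume (1.2), with $\bar r=\infty$ and $K$ strictly decreasing. For every $\sigma>0$ and $\ell\in\mathbb R$, each non-zero solution $u\in C^2(M;[0,1])$ of (1.1) that vanishes at infinity is a strictly decreasing function of $r$.*

**Corollary 1.3.** *Assume (1.2), with $K$ strictly decreasing, and let $1\le k\le n-1$. A smooth, closed, connected, embedded hypersurface of $M$ with constant $k$-th mean curvature is a sphere centered at the pole.*

### 1.3. Relation of Theorem 1.1 to earlier results

In $\mathbb R^n$, statement (i) and the analogue of (ii) are due to Gidas, Ni and Nirenberg [GNN1, GNN2]; see [BN, Li] for fully nonlinear equations. The extensions to manifolds in [KP, ADG] use isometric reflections. The integral methods of [Se, DPV] avoid reflections, but concern flat spaces and nonnegative nonlinearities, with further restrictions when $n\ge3$. On models of variable curvature, work has concentrated on radial solutions; see [BFG, MS]. To our knowledge, (i) and (ii) are new for every model of non-constant curvature, already for $\Delta u+f(u)=0$ with general $f$.

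The case $k=1$ of Corollary 1.3 follows from [Br]; see also [Mon] for star-shaped hypersurfaces and [Ri] for curves. The results for higher order mean curvatures in warped products that we know, such as [BE, WX], require star-shapedness or convexity and special curvature functions. Statement (iii) has none of these restrictions.

Statement (iv) keeps every level set in an annulus of width $2\lambda$ for all times. In $\mathbb R^n$, estimates of this type go back to Jones [J], and reflection arguments for compactly supported data exclude bubbling in the diffused volume-preserving flow [BMR].

### 1.4. Remarks on the assumptions

The monotonicity of $K$ cannot be dropped from (i), and it is necessary for (iv), even for the heat equation; see Proposition 6.1.

For $n\ge3$, Brendle needs only that the scalar curvature be nonincreasing, which is weaker than (1.2). We do not know whether this suffices for (i) or (ii), and we do not treat spaces with a horizon. We also do not address uniqueness of the radial profile.

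### 1.5. Organization of the paper and proof of Theorem 1.1

In $\mathbb R^n$, the method of moving planes compares the values of $u$ at two mirror points. These points are reached by leaving the foot point of the mirror along two segments of equal length, in mirrored directions. This description makes sense in $M$.

In Section 2 we show that the inward geodesic meets more curvature than the outward one. As a result, the set of such pairs is convex in the directions needed by the maximum principle. Under positive curvature the geodesics may focus. In Section 3 we deal with this by viewing them as light rays and working with causal futures. Section 4 proves (i) and (ii), Section 5 proves (iii), and Section 6 proves (iv) and the sharpness statements. Standard facts are recalled in Appendix A.

Moving two points as mirror images is the idea behind the couplings of Kendall and Cranston [Ke, Cr] and behind two-point maximum principles such as [AC]. The continuation argument is modeled on [BN].

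## 2. Mirror rays

Set $\varrho=\int_0^rh$ and
$$\delta(x,y)=\varrho(y)-\varrho(x).$$
Given a linear isometry $O:T_yM\to T_xM$ and a $C^2$ function $\Psi$ near $(x,y)\in M\times M$, define a vector and a quadratic form on $T_yM$ by
$$D\Psi\cdot\eta=d\Psi(O\eta,\eta),\qquad D^2\Psi(\eta,\eta)=\nabla^2\Psi\big((O\eta,\eta),(O\eta,\eta)\big).$$

A **mirror ray** consists of a point $z\ne o$ and a unit vector $e\in T_zM$ with $e_r=e\cdot\partial_r>0$. With $\bar e=e-2e_r\partial_r$, put
$$x(s)=\exp_z(s\bar e),\qquad y(s)=\exp_z(se),\qquad s>0.$$
We call $(x(s),y(s))$ a **mirror pair** with vertex $z$. Its **mirror isometry** $O$ is parallel transport along $y$ back to $z$, followed by the reflection across $\partial_r^\perp$, followed by parallel transport along $x$. Thus $O\dot y=\dot x$.

The two geodesics lie in a plane $\Pi$ through $o$ and have the same angular momentum $J$. Choose a parallel orthonormal frame $E_1,\dots,E_{n-1}$ of $\dot y^\perp$, with $E_1$ tangent to $\Pi$. In the frames $E_i$ and $OE_i$, the two Jacobi operators are diagonal. By Appendix A.1, their eigenvalues are $k_i(r(y))$ and $k_i(r(x))$, where
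$$k_1=K,\qquad k_i=K+\frac{J^2Q}{h^4}\quad(i\ge2),\qquad Q=1-(h')^2+hh''.$$

**Lemma 2.1.** *Every mirror pair has $r(x)<r(y)$. Moreover:*

*(a) $k_i(r(x))\ge k_i(r(y))$, with strict inequality if $K$ is strictly decreasing.*

*(b) On mirror pairs with $r(z)\ge\lambda>0$ and $r(y)\le R<\bar r$, we have $|D\delta|\ge c(\lambda,R)>0$.*

*(c) Suppose $\delta\to0$ along a sequence of pairs as in (b). Along a subsequence, $x$ and $y$ have a common limit, $O$ converges to the reflection across $\mathbf n^\perp$ for a unit vector $\mathbf n$, and $D\delta$ converges to a multiple of $\mathbf n$ of length at least $2h(\lambda)$.*

*Proof.* An isometry of $M$ fixing $o$ and $z$ sends $\bar e$ to $-e$. Hence $r(x(s))=r(y(-s))$. The function $\phi(s)=\varrho(y(s))$ is strictly convex and even about its minimum point, which is negative because $\phi'(0)>0$. So $x(s)$ is defined as long as $y(s)$ is, and
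$$\delta=\phi(s)-\phi(-s)>0,\qquad D\delta\cdot\dot y=\phi'(s)+\phi'(-s)>0.\tag{2.1}$$

Since $Q(0)=0$ and $Q'=-h^2K'$, we have $Q\ge0$. On the range $h\ge J$ of the geodesics, for $i\ge2$,
$$k_i'=K'\Big(1-\frac{J^2}{h^2}\Big)-\frac{4J^2Qh'}{h^5}\le0.\tag{2.2}$$
This proves (a).

For (b) and (c), put $v=se$. The quantities $x,y,O,\delta,D\delta$ extend continuously to the compact set of $(z,v)$ with $r(z)\ge\lambda$, $v_r\ge0$ and $\exp_zv\in\overline{B_R}$. When $v_r>0$, both $\delta$ and $D\delta$ are non-zero by (2.1).

When $v_r=0$, we have $x=y$, and $O$ is the reflection across $\mathbf n^\perp$, where $\mathbf n$ is the parallel transport of $\partial_r(z)$. Since $\nabla^2\varrho=h'g$ and $\mathbf n$ is normal to the geodesic, $\nabla\varrho\cdot\mathbf n$ is constant along it. Hence
$$D\delta=\nabla\varrho(y)-O^*\nabla\varrho(y)=2h(r(z))\,\mathbf n.$$
Both statements follow by compactness. ∎

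With $h$ and $h'$ evaluated at $r(z)$, let $\gamma_1=2h'/(he_r)$ and $\gamma_i=2e_rh'/h$ for $i\ge2$. For each $i$, consider the system
$$\begin{gathered}a''+k_i(r(x))\,a=0,\qquad b''+k_i(r(y))\,b=0,\\ a(0)=b(0),\qquad b'(0)-a'(0)=\gamma_i\,b(0).\end{gathered}\tag{2.3}$$
Its solutions are spanned by $(a_1,b_1)$ and $(a_2,b_2)$, whose initial data $(a,b,a',b')$ are $(0,0,1,1)$ and $(1,1,0,\gamma_i)$. Put
$$N_i=a_1b_2-a_2b_1=\gamma_is^2+O(s^3).$$
The **focal time** $s_*$ is the first positive zero of any $N_i$. We set $s_*=\infty$ if there is none.

**Theorem 2.2.** *For $0<s<s_*$, the map $(z,e,s)\mapsto(x,y)$ is a local diffeomorphism. Let $\Lambda(x,y)=r(z)$ be the function it defines near the mirror pair. Then*
$$2e_r\nabla\Lambda=(-\dot x,\dot y),\qquad 2e_rD^2\Lambda(\eta,\eta)=\sum_ic_i(s)\,(\eta\cdot E_i)^2,\tag{2.4}$$
*where*
$$c_i(s)=\frac1{N_i(s)}\int_0^s\big[k_i(r(x))-k_i(r(y))\big]N_i\ \ge0.\tag{2.5}$$
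*If $s_*<\infty$, then some $c_i(s)$ tends to $+\infty$ as $s\uparrow s_*$.*

*Proof. Step one: variations of the ray.* Consider a variation of $(z,e,s)$. Let $\zeta,\xi,\eta$ be the velocities of $z,x,y$. The two lengths remain equal, so the first variation formula gives
$$\dot y\cdot\eta-\dot x\cdot\xi=\zeta\cdot(e-\bar e)=2e_r\,\zeta\cdot\partial_r.\tag{2.6}$$

Suppose $\zeta\perp\partial_r$. Let $Y_x,Y_y$ be the Jacobi fields of the variation, so that $Y_x(0)=Y_y(0)=\zeta$. Differentiate $\bar e=e-2e_r\partial_r$, using $\nabla_\zeta\partial_r=(h'/h)\zeta$. This gives, at $z$,
$$Y_y'-O^*Y_x'=\frac{2h'}{h}\big[e_r\zeta-(e\cdot\zeta)\partial_r\big].$$
The $E_i$-component of the right side is $\gamma_i\,\zeta\cdot E_i$. Hence $a=Y_x\cdot OE_i$ and $b=Y_y\cdot E_i$ solve (2.3).

If $\xi=\eta=0$, then (2.6) gives $\zeta\perp\partial_r$. Since $N_i(s)\neq0$ for all $i$, the normal parts of $Y_x$ and $Y_y$ vanish identically. Thus $\zeta$ is parallel to $e$ and orthogonal to $\partial_r$, so $\zeta=0$. The variations of $e$ and $s$ then vanish too. Both spaces have dimension $2n$, so the map is a local diffeomorphism. The first identity in (2.4) is (2.6).

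*Step two: the Hessian.* Since $O\dot y=\dot x$, the vector $(O\eta,\eta)$ is tangent to the level set of $\Lambda$. Differentiate the first identity in (2.4) along this vector, and take the product with the same vector. We obtain
$$2e_rD^2\Lambda(\eta,\eta)=Y_y'\cdot Y_y-Y_x'\cdot Y_x=\sum_ic_i\,(\eta\cdot E_i)^2.$$
Here $c_i=b'(s)-a'(s)$ for the solution of (2.3) with $a(s)=b(s)=1$.

Put $d_j=b_j-a_j$. That solution is $[d_2(s)(a_1,b_1)-d_1(s)(a_2,b_2)]/N_i(s)$, so
$$c_i=\frac{d_2d_1'-d_1d_2'}{N_i}.$$
With $q=k_i(r(x))-k_i(r(y))$, we have $d_j''=-k_i(r(y))d_j+qa_j$. Therefore
$$(d_2d_1'-d_1d_2')'=q\,(d_2a_1-d_1a_2)=qN_i.$$
The numerator vanishes at $s=0$, and (2.5) follows.

*Step three: focusing.* Let $N_i(s_*)=0$. It suffices to show that $q\not\equiv0$ on $[0,s_*]$. If $q\equiv0$, then $N_i=\gamma_ib_1^2$. Moreover $k_i$ is constant between $r(x)$ and $r(y)$, so (2.2) forces $k_i=K$ along $y$. The function $\phi'$ from Lemma 2.1 is a positive solution of $b''+K(r(y))b=0$. By Sturm's separation theorem $b_1(s_*)\ne0$, a contradiction. ∎

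## 3. The comparison sets

On $\mathcal N=\{(t,x):r(x)<t<\bar r\}$ consider the Lorentzian metric $-dt^2+g_t$, where
$$g_t=dr^2+\frac{g_{\mathbb S^{n-1}}}{h(r)^{-2}-h(t)^{-2}}.$$
We have $g_t\ge g$. If $Z_{ij}$ are the rotation fields of $\mathbb R^n$, then
$$g_t^{-1}=g^{-1}-h(t)^{-2}\sum_{i<j}Z_{ij}\otimes Z_{ij}.\tag{3.1}$$
In particular, $g_t$ is smooth at the pole.

Let $\lambda>0$, and write $y=t\omega$ with $\omega\in\mathbb S^{n-1}$. We say that $(x,y)\in\mathcal P_\lambda$ if $t\ge\lambda$ and there is a Lipschitz curve $X:[\lambda,t]\to M$ such that:

- $X(\lambda)=\lambda\omega$ and $X(t)=x$;
- $|\dot X|_g\le1$ almost everywhere;
- $g_\tau(\dot X,\dot X)\le1$ at almost every $\tau$ with $r(X(\tau))<\tau$.

Along such a curve $\tau-r(X(\tau))$ is nondecreasing. Thus $X(\tau)=\tau\omega$ up to some time $\lambda'\ge\lambda$. After that time, $(\tau,X(\tau))$ is a causal curve in $\mathcal N$.

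**Lemma 3.1.** *The sets $\mathcal P_\lambda$ are $O(n)$-invariant and decrease with $\lambda$. The set $\{(\lambda,p):p\in\mathcal P_\lambda\}$ is closed in $(0,\infty)\times M\times M$. If $(x,y)\in\mathcal P_\lambda$ and $x\ne y$, then $r(x)<r(y)$. Finally, $\mathcal P_\lambda$ contains both types of pairs listed in Theorem 1.1(iv).*

*Proof.* Invariance is clear. Monotonicity follows by adding an initial radial segment. Closedness follows from the Arzelà–Ascoli theorem and (C3). If $r(x)=r(y)$, then $X$ is radial and $x=y$.

For the last statement, let $X$ move radially with unit speed until it reaches $x$, and then rest. For pairs of the first type, it goes through the pole. ∎

**Lemma 3.2.**

*(a) Every mirror pair with $r(z)\ge\lambda$ belongs to $\mathcal P_\lambda$.*

*(b) Every $(x,y)\in\partial\mathcal P_\lambda$ with $x\ne y$ is a mirror pair with $r(z)\ge\lambda$ and $s\le s_*$.*

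*(c) If $(x,y)\in\mathcal P_\lambda$ and $x\ne y$, there are $x_j\to x$ and $\lambda_j>\lambda$ with $(x_j,y)\in\mathcal P_{\lambda_j}$.*

*Proof. Step one: light rays are mirror rays.* Given a mirror ray, rotate both points within $\Pi$ so that $y(s)$ stays on a fixed half-line $\mathbb R_+\omega$. Write $(X(s),t(s)\omega)$ for the rotated pair. The angular velocity of $X$ is $J(h(r)^{-2}-h(t)^{-2})$, where $r=r(X)$. Hence
$$g_t(\dot X,\dot X)=1-\frac{J^2}{h(r)^2}+J^2\big(h(r)^{-2}-h(t)^{-2}\big)=\dot t^{\,2}.$$
The curve $(t,X)$ is therefore null, which proves (a).

Conversely, take a null geodesic of $\mathcal N$ that tends to $(\lambda',\lambda'\omega)$ in the past. By (3.1), its Hamiltonian is
$$\tfrac12\big(|\xi|_g^2-h(t)^{-2}J^2-\xi_t^2\big),\qquad J^2=\sum_{i<j}\xi(Z_{ij})^2.$$
The functions $|\xi|_g$ and $\xi(Z_{ij})$ are conserved. Normalize $|\xi|_g=1$, so that $\dot t=(1-J^2/h(t)^2)^{1/2}$. Since $J\le h(\lambda')$ and $h'>0$, the limit point is reached at a finite value of the parameter, which we take to be $0$.

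The flows of $|\xi|_g^2/2$ and $J^2/2$ commute, and the second is a rotation in the plane of motion. Rotate $X(s)$ and $t(s)\omega$ in this plane by the angle $\int_0^sJ/h(t)^2$. The results are unit speed geodesics of $M$, which start at $z=\lambda'\omega$ and have the same angular momentum. They are distinct, because $r(X)<t$. Their initial velocities are therefore $\bar e$ and $e$, with $e_r>0$.

*Step two: boundary points.* Let $p=(x,t\omega)\in\partial\mathcal P_\lambda$ be off the diagonal. Let $\mathcal C$ be the set of $(t',x')\in\mathcal N$ with $(x',t'\omega)\in\mathcal P_\lambda$. Then
$$(t,x)\ \text{is not in the chronological future of any point of }\mathcal C.\tag{3.2}$$
Otherwise, by (C1) and rotation invariance, $p$ would be interior to $\mathcal P_\lambda$.

By (C1) again, a curve defining $p$ is a null geodesic after the time $\lambda'$. By step one, $p$ is a mirror pair of some length $s$, with $r(z)=\lambda'\ge\lambda$. For $0<s'\le s$ put
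$$p(s')=(X(s'),t(s')\omega).$$
This is the pair of length $s'$ on a rotated copy of the ray. If $s'<s_*$, then by (a) the function $\Lambda$ of Theorem 2.2 satisfies
$$\{\Lambda\ge\lambda'\}\subset\mathcal P_\lambda\quad\text{near }p(s').\tag{3.3}$$

Suppose that $s_*<s$. Take a point of the null geodesic slightly after the parameter $s_*$. By (3.2) and (C1), its chronological past does not meet $\mathcal C$. By (C2), there is a smooth function $\Xi_0$ near $(t(s_*),X(s_*))$ with $d\Xi_0\ne0$ that vanishes on the geodesic and is nonnegative on $\mathcal C$.

For $y'$ near $t(s_*)\omega$, choose rotations $\mathcal R_{y'}$ depending smoothly on $y'$, which send $y'/|y'|$ to $\omega$ and equal the identity when $y'/|y'|=\omega$. Set
$$\Xi(x',y')=\Xi_0\big(r(y'),\mathcal R_{y'}x'\big).$$
Near $p(s_*)$, this function has non-zero gradient, is nonnegative on $\mathcal P_\lambda$, and vanishes at the points $p(s')$.

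Let $s'\uparrow s_*$. By (3.3), (2.4) and Appendix A.2, at $p(s')$ we have
$$\nabla\Xi=\mu(-\dot x,\dot y),\qquad D^2\Xi(\eta,\eta)\ge\mu\sum_ic_i(s')(\eta\cdot E_i)^2,$$
with $\mu$ bounded below by a positive constant. So all the $c_i(s')$ stay bounded, contradicting Theorem 2.2. This proves (b).

*Step three: proof of (c).* Write $y=t\omega$, and let $t_0\le t$ be the least number with $(x,t_0\omega)\in\mathcal P_\lambda$. If $x=t_0\omega$, take $x_j=\lambda_j\omega$ with $\lambda_j\downarrow t_0$.

Otherwise $(x,t_0\omega)$ is a mirror pair by (b). Move its vertex slightly outward, stop the new ray when the outer point has radius $t_0$, and rotate. This gives $(x_j,t_0\omega)\in\mathcal P_{\lambda_j}$ with $x_j\to x$ and $\lambda_j>\lambda$. Extending the defining curves by constants gives $(x_j,y)\in\mathcal P_{\lambda_j}$. ∎

We now assign an isometry $O$ and a unit vector $\nu\in T_yM$ to each off-diagonal point of $\mathcal P_\lambda$.

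- At a boundary point, choose a ray as in step two. Take its mirror isometry and $\nu=\dot y$.
- At an interior point, take any $\nu$ and any $O$ with $O\partial_r=-\partial_r$. If $x=o$, any $O$ will do.

In the second case $|D\delta|=h(r(x))+h(r(y))$. Together with Lemma 2.1(b), this gives
$$|D\delta|\ge c(\lambda_1,R)>0\qquad\text{whenever }\lambda\ge\lambda_1>0\text{ and }r(y)\le R.\tag{3.4}$$
No continuity of this assignment is needed. We write $\eta^\perp$ for the component of $\eta$ orthogonal to $\nu$.

**Theorem 3.3 (Minimum principle).** *Let $p=(x,y)\in\mathcal P_\lambda$ with $x\neq y$. There is $c_p\ge0$, positive if $K$ is strictly decreasing, such that the following holds for every $\Psi$ of class $C^2$ near $p$.*

*(a) If $\Psi$ has a local minimum on $\mathcal P_\lambda$ at $p$, then for some $\mu\ge0$,*
$$\nabla\Psi=\mu(-O\nu,\nu),\qquad D^2\Psi(\eta,\eta)\ge\mu c_p|\eta^\perp|^2.$$
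*In particular, $D\Psi=0$ and $D^2\Psi\ge0$.*

*(b) Let $d$ be smooth near $y$, with $d(y)=0$ and $\nabla d(y)\ne0$. If $\Psi$ has a local minimum at $p$ on $\{(x',y')\in\mathcal P_\lambda:d(y')\ge0\}$, then for some $\mu,\mu'\ge0$,*
$$\nabla\Psi=\mu(-O\nu,\nu)+\mu'(0,\nabla d),$$
$$D^2\Psi(\eta,\eta)\ge\mu'\nabla^2d(\eta,\eta)+\mu c_p|\eta^\perp|^2\qquad\text{for }\eta\perp\nabla d(y).$$

*In both cases $\mu=0$ if $p$ is interior to $\mathcal P_\lambda$.*

*Proof.* For interior points this is Appendix A.2. Let $p=p(s)$ be a boundary point, with the notation of Lemma 3.2. Since $s=s_*$ is possible, we argue at $p(s')$ and let $s'\uparrow s$.

Extend $dX/dt$ to a smooth field $\mathbf b(\tau,x')$ near $(t,x)$ with $g_\tau(\mathbf b,\mathbf b)=1$. On pairs near $p$, consider the vector field
$$(x',y')\mapsto\big(\mathbf b(r(y'),x'),\,\partial_r\big).$$
Its forward flow extends the curves in the definition of $\mathcal P_\lambda$, so it maps $\mathcal P_\lambda$ into itself. Let $\mathcal T$ be the flow for the time $t-t(s')$. Then $\mathcal T(p(s'))=p$, and $\mathcal T\to\mathrm{id}$ in $C^2$ as $s'\uparrow s$.

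In case (b), regard $d$ as a function of the pair. By (3.3), $\Psi\circ\mathcal T$ has a local minimum at $p(s')$ under the constraints $\Lambda\ge\lambda'$ and $d\circ\mathcal T\ge0$. The gradients of the constraints, the first multiplied by $2e_r$, converge to the independent vectors $(-O\nu,\nu)$ and $(0,\nabla d)$. Hence Appendix A.2 applies, and the multipliers converge.

Use its second order inequality on the vectors $(O\eta,\eta)$ at $p(s')$ that are tangent to the second constraint. The corresponding $\eta$ form hyperplanes converging to $\nabla d(y)^\perp$. By (2.4), passing to the limit gives (b), with any $c_p\ge0$ such that $c_i(s')\ge c_p$ for all $i$ and all $s'$ near $s$. If $K$ is strictly decreasing, then (2.5) and Lemma 2.1(a) allow $c_p>0$.

Case (a) is the same argument with only the first constraint. ∎

## 4. Proof of the symmetry theorem

We prove Theorem 1.1(i) and (ii) together. Let $\Omega$ be $B_R$ or $M$, respectively, and consider only pairs with $y\in\overline\Omega$. Put
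$$w(x,y)=u(x)-u(y),\qquad\mathcal L\Psi=\mathcal M^-(D^2\Psi)-L|D\Psi|.$$
Then
$$Dw=O^*\nabla u(x)-\nabla u(y),\qquad D^2w=O^*\nabla^2u(x)\,O-\nabla^2u(y).$$
Subtract the equations at $x$ and $y$, and use the invariance of $F$. At off-diagonal pairs with $y\in\Omega$ we obtain
$$\mathcal Lw\le L|w|.\tag{4.1}$$
In case (ii), (1.4) also gives
$$\mathcal Lw\le-c_0|w|\qquad\text{if }u(x)\le u(y)\le u_*.\tag{4.2}$$
By Theorem 3.3(a), if $w-\varphi$ has a local minimum on $\mathcal P_\lambda$ at such a pair, then
$$\mathcal L\varphi\le\mathcal Lw.\tag{4.3}$$

*Step one: if $w\ge0$ on $\mathcal P_\lambda$, then $w>0$ off the diagonal.* Suppose that the set $Z$ of off-diagonal zeros is non-empty. On $Z$ we have $y\in\Omega$, because $w=u(x)>0$ at off-diagonal pairs with $y\in\partial B_R$.

In case (i), let $\psi=\delta$.

In case (ii), first note that $\nabla u(y)=0$ on $Z$. Otherwise Theorem 3.3(a), applied to $w$, would have $\mu c_p>0$. This would give $\mathcal Lw>0$, against (4.1). Let $\psi=u(y)\tanh\delta$.

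In both cases $\psi$ attains a positive maximum over $Z$ at some $p_0$. By (3.4), $|D\psi|\ge c>0$ on $\mathcal P_\lambda$ near $p_0$. On a small closed ball $U$ around $p_0$, put
$$\tilde\psi=\psi-\psi(p_0)-\operatorname{dist}(\cdot,p_0)^2,\qquad\varphi=e^{\alpha\tilde\psi}-1.$$
For large $\alpha$,
$$\mathcal L\varphi\ge(c\alpha^2-C\alpha)e^{\alpha\tilde\psi}>L\varphi\qquad\text{on }U\cap\mathcal P_\lambda.$$

At points of $\partial U\cap\mathcal P_\lambda$ where $\varphi\ge0$, we have $\psi>\psi(p_0)$, and hence $w>0$. So $w-\varepsilon\varphi>0$ on $\partial U\cap\mathcal P_\lambda$ for small $\varepsilon>0$. Since $w-\varepsilon\varphi$ vanishes at $p_0$, it has a nonpositive minimum inside $U$. There, (4.3) and (4.1) give
$$\varepsilon\mathcal L\varphi\le Lw\le\varepsilon L\varphi,$$
a contradiction.

*Step two: starting the process.* Let
$$\lambda_0=\inf\{\lambda>0:w\ge0\text{ on }\mathcal P_\lambda\}.$$
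In case (i), $\lambda_0\le R$, since $\mathcal P_R$ contains only diagonal pairs.

In case (ii), choose $R_1$ with $u\le u_*$ outside $B_{R_1}$. We have $w\ge-u(y)$ and $r(x)\le r(y)$, so a negative infimum of $w$ on $\mathcal P_{R_1}$ would be attained. This contradicts (4.2) and (4.3) with $\varphi$ constant. Hence $\lambda_0\le R_1$.

*Step three: $\lambda_0=0$.* Suppose $\lambda_0>0$. By Lemma 3.2(c), $w\ge0$ on $\mathcal P_{\lambda_0}$. By step one, $w>0$ there off the diagonal.

In case (i), let $R_2=R$ and $\chi\equiv1$. In case (ii), let $R_2=R_1+1$, and take $\chi\in C_c^\infty(B_{R_2};[0,1])$ with $\chi=1$ on $B_{R_1}$. Let $k\ge1$ and $0<\delta_1\le1/k$ be constants to be chosen, and set
$$\beta=1-\tfrac k2\,\chi(y)\min\{\delta,\delta_1\}^2\in[\tfrac12,1].$$
By Lemma 3.1 and compactness, there is $\lambda\in(\lambda_0/2,\lambda_0)$ such that
$$w>0\quad\text{on }\mathcal P_\lambda\cap\{\delta\ge\delta_1,\ r(y)\le R_2\}.$$

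By the definition of $\lambda_0$, the function $w/\beta$ has a negative minimum $m$ on $\mathcal P_\lambda$. At a minimum point we have $x\ne y$ and $y\in\Omega$. Moreover, either $\delta<\delta_1$ or $r(y)>R_2$, so $\beta$ is smooth nearby. Apply (4.3) with $\varphi=m\beta$, and use (3.4). We get
$$\mathcal Lw\ge|m|\,\mathcal L(-\beta)\ge|m|\big(ck\chi(y)-Ck\delta_1\big),$$
where $c,C>0$ do not depend on $k$ or $\delta_1$.

- If $\chi(y)=1$, then (4.1) gives $ck-Ck\delta_1\le L$.
- If $\chi(y)<1$, we are in case (ii) with $u(x)<u(y)\le u_*$. Then (4.2) gives $Ck\delta_1\ge c_0/2$.

Both are false if we first take $k$ large and then $\delta_1$ small.

*Step four: conclusion.* If $r(x)<r(y)$, then $(x,y)\in\mathcal P_\lambda$ for small $\lambda$, by Lemma 3.1. By steps one and three, $u(x)>u(y)$. By continuity, $u$ is constant on centered spheres. ∎

*Proof of Corollary 1.2.* The function $f=\sigma\ell V'-W'$ is $C^1$ on $[0,1]$, with $f(0)=0$ and $f'(0)=-W''(0)<0$. By the strong maximum principle, $u>0$. Apply Theorem 1.1(ii) to $F=2\sigma^2\operatorname{tr}A+f(u)$. ∎

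## 5. Proof of the Alexandrov-type theorem

We prove Theorem 1.1(iii). Let $\Sigma=\partial\Omega$, and let $d$ be the signed distance from $\Sigma$, positive in $\Omega$. It is smooth near $\Sigma$. The second fundamental form of $\Sigma$ is $S=-\nabla^2d$, restricted to $T\Sigma$.

The convex hull of the curvature vectors of $\Sigma$ is a compact subset of $\Gamma$. Hence, for $x',y\in\Sigma$,
$$0=G(\kappa(y))-G(\kappa(x'))=\sum_iG_i\,\big(\kappa_i(y)-\kappa_i(x')\big),\tag{5.1}$$
with coefficients $G_i\in[1/C,C]$.

Consider only pairs with $y\in\overline\Omega$, and let
$$\lambda_0=\inf\{\lambda>0:d(x)\ge0\text{ on }\mathcal P_\lambda\}\le\max_{\overline\Omega}r.$$
Suppose $\lambda_0>0$. By Lemma 3.2(c), $d(x)\ge0$ on $\mathcal P_{\lambda_0}$.

*Step one: $d(x)>0$ at off-diagonal points of $\mathcal P_{\lambda_0}$.* Otherwise $\Psi=d(x)$ has a zero minimum at such a point. Its gradient $(\nabla d(x),0)$ is not a multiple of $(-O\nu,\nu)$. By Theorem 3.3(a), $y$ cannot lie in $\Omega$, so $y\in\Sigma$.

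Theorem 3.3(b) now gives
$$\nabla d(x)=-\mu O\nu,\qquad\mu'\nabla d(y)=-\mu\nu.$$
Thus $\mu=\mu'=1$ and $T_y\Sigma=\nu^\perp$. The second order inequality reads
$$S_y(\eta,\eta)\ge S_x(O\eta,O\eta)+c_p|\eta|^2\qquad\text{on }T_y\Sigma,$$
with $c_p>0$. So $\kappa_i(y)>\kappa_i(x)$ for every $i$, against (5.1).

*Step two: continuation near the diagonal.* Let $k\ge1$, $0<\delta_1\le1/k$ and $\beta=1-k\delta^2/2$. Below, $c$ and $C$ do not depend on $k$ or $\delta_1$. By step one and compactness, there is $\lambda\in(\lambda_0/2,\lambda_0)$ with $d(x)>0$ on $\mathcal P_\lambda\cap\{\delta\ge\delta_1\}$.

By the definition of $\lambda_0$, the function $d(x)/\beta$ has a negative minimum $m$ on $\mathcal P_\lambda\cap\{\delta\le\delta_1\}$. At a minimum point, $0<\delta<\delta_1$ and
$$|d(x)|\le|m|\le2\operatorname{dist}(x,y).$$
The right side tends to zero uniformly as $\delta_1\to0$.

Apply Theorem 3.3 to $\Psi=d(x)-m\beta$. Note that $|\nabla\beta|\le C$. For small $\delta_1$, both $\nabla_x\Psi$ and $D\Psi$ are non-zero. The first fact shows that $\mu>0$, so the point is a mirror pair with $r(z)\ge\lambda$. The second shows that $y\in\Sigma$. Moreover,
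$$O^*\nabla d(x)-mD\beta=\mu'\nabla d(y),$$
and therefore
$$|\mu'-1|+|O^*\nabla d(x)-\nabla d(y)|\le C|m|.\tag{5.2}$$

Let $A$ be the restriction of $-O^*\nabla^2d(x)\,O$ to $T_y\Sigma$, and let $\xi$ be the projection of $D\delta$ on $T_y\Sigma$. The second order inequality gives
$$S_y-A\ge|m|\,(k\,\xi\otimes\xi-C\,\mathrm{Id}).$$
Let $x'$ be the point of $\Sigma$ nearest to $x$. By (5.2) and $|d(x)|\le|m|$, the ordered eigenvalues of $A$ are within $C|m|$ of the $\kappa_i(x')$. Hence
$$\kappa_i(y)-\kappa_i(x')\ge-C|m|,\qquad\sum_i\big(\kappa_i(y)-\kappa_i(x')\big)\ge|m|\,(k|\xi|^2-C).$$
Inserting these bounds in (5.1) yields
$$k|\xi|^2\le C.\tag{5.3}$$

Fix $k$ and let $\delta_1\to0$. By Lemma 2.1(c), along a subsequence $x$ and $y$ have a common limit and $O$ tends to the reflection across some $\mathbf n^\perp$. By (5.2), this reflection fixes $\nabla d$. So $\mathbf n$ is tangent to $\Sigma$, and $\liminf|\xi|\ge2h(\lambda_0/2)$. For large $k$ this contradicts (5.3).

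*Step three: conclusion.* We have shown that $\lambda_0=0$. By Lemma 3.1, $y\in\overline\Omega$ and $r(x)<r(y)$ imply $x\in\overline\Omega$. Thus $\overline\Omega$ is a closed centered ball. Since $\partial\Omega$ is smooth, $\Omega$ is its interior. ∎

*Proof of Corollary 1.3.* The hypersurface bounds a domain $\Omega\Subset M$. At a point farthest from $o$, all its principal curvatures are at least $h'/h>0$. The $k$-th elementary symmetric function of $\kappa$ is therefore a positive constant. By connectedness, $\kappa$ lies everywhere in the Gårding cone $\Gamma_k$. This cone is convex, and that function has positive partial derivatives on it [G]. Apply Theorem 1.1(iii). ∎

## 6. Flows and the role of the curvature assumption

*Proof of Theorem 1.1(iv).* Let $w=u(x,t)-u(y,t)$ on $\mathcal P_\lambda\times[0,T]$. Since $r(y)\ge\lambda$, we have $w\ge0$ at $t=0$.

If $w$ is negative somewhere, then $e^{-(L+1)t}w$ attains a negative minimum, at a point with $t>0$ and $x\ne y$. There $\partial_tw\le(L+1)w$. By Theorem 3.3(a), $Dw=0$ and $D^2w\ge0$. So (1.3) gives $\partial_tw\ge-L|w|=Lw$, which is incompatible with $w<0$.

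Hence $w\ge0$, and Lemma 3.1 concludes the proof. ∎

**Proposition 6.1.** *Let $\bar r=\infty$ and $h'>0$, without assuming that $K$ is monotone.*

*(a) If the conclusion of Theorem 1.1(iv) holds for the heat equation for every $\lambda>0$, then $K$ is nonincreasing.*

*(b) Let $h''\ge0$ be compactly supported and not identically zero. Let $q>1$ with $(n-2)q<n+2$. For every large $R$, the equation $-\Delta u+u=u^q$ has a non-radial positive solution in $B_R$ with zero boundary values.*

*Proof.* (a) Let $p_t$ be the minimal heat kernel. Since $\Delta e^{-r}\le e^{-r}$, the solutions it generates from compactly supported data vanish at infinity, uniformly on bounded time intervals.

Suppose $K'(\lambda)>0$. Put $z=\lambda\omega$, $x=(\lambda-s)\omega$ and $y=(\lambda+s)\omega$, with $s$ small. Approximating the Dirac mass at $z$ by data supported in $B_\lambda$ gives $p_t(z,x)\ge p_t(z,y)$. On the other hand, as $t\to0$,
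$$p_t(z,x)\sim(4\pi t)^{-n/2}e^{-s^2/4t}\big(s/a_1(s)\big)^{(n-1)/2},$$
and the same holds for $y$ with $b_1$ in place of $a_1$; see [Mol]. Here $a_1,b_1$ are the solutions of (2.3) along the radial ray. Sturm's comparison theorem gives $b_1(s)<a_1(s)$, a contradiction.

(b) Let $I(B_R)$ be the infimum of $\int|\nabla v|^2+v^2$ over $v\in H^1_0(B_R)$ with $\|v\|_{q+1}=1$. Let $I_0$ be the corresponding infimum in $\mathbb R^n$. Far from the pole, balls of any fixed radius converge to Euclidean balls. Hence $\lim_{R\to\infty}I(B_R)\le I_0$.

Transplant radial functions to $\mathbb R^n$ by the volume-preserving change of variable $\rho^n=n\int_0^rh^{n-1}$. The Dirichlet integral acquires the bounded weight $(h/\rho)^{2(n-1)}$. Since $h'\ge1$, this weight is at least $1$, and it exceeds $1$ for large $\rho$.

By the compact embedding of radial $H^1$ functions in $L^{q+1}$ [St], the weighted radial infimum is attained. It is strictly larger than $I_0$, since a Euclidean minimizer is not constant near infinity. So, for large $R$, the positive minimizers of $I(B_R)$ are not radial. A multiple of any of them solves the equation. ∎

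## Appendix A. Standard facts

### A.1. Geometry of the model

We have $\nabla^2\varrho=h'g$, and $\nabla_\zeta\partial_r=(h'/h)\zeta$ for $\zeta\perp\partial_r$. Planes through $o$ are totally geodesic, and every geodesic lies in one of them. A unit speed geodesic with angular momentum $J$ has angular velocity $J/h^2$ and satisfies $\dot r^2=1-J^2/h^2$. Along it, $\varrho$ is strictly convex and even about its minimum point.

The curvature operator has the eigenvalue $K$ on planes containing $\partial_r$, and the eigenvalue $(1-(h')^2)/h^2=K+Q/h^2$ on planes orthogonal to $\partial_r$. The formulas for $k_i$ follow.

### A.2. Lagrange multipliers

Let $\Psi$ and $\Xi_j$ be of class $C^2$, with $\Xi_j(p)=0$ and with the $\nabla\Xi_j(p)$ linearly independent. If $\Psi$ has a local minimum at $p$ on $\bigcap_j\{\Xi_j\ge0\}$, then there are $\mu_j\ge0$ such that, at $p$,
$$\nabla\Psi=\sum_j\mu_j\nabla\Xi_j,\qquad\nabla^2\Psi\ge\sum_j\mu_j\nabla^2\Xi_j\quad\text{on }\bigcap_j\ker d\Xi_j.$$

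### A.3. Causality

We use the following facts about smooth time-oriented Lorentzian manifolds; see [HE, Mi].

**(C1)** Chronological futures are open. If a future-directed Lipschitz causal curve is not a reparametrized null geodesic, its endpoint lies in the chronological future of its starting point.

**(C2)** In a convex normal neighborhood of a point, the past light cone is a smooth hypersurface away from its vertex. Its interior lies in the chronological past of that point.

**(C3)** A uniform limit of equi-Lipschitz future-directed causal curves is causal.
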